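\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Spe}{\operatorname{Sp}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\pH}{{}^{p}\!H}

\title{Lipschitz Invariance of Weights on Complex Algebraic Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Deligne's weight filtration under bi-Lipschitz, and more generally quasisymmetric, homeomorphisms of complex algebraic varieties. The filtration is known not to be a topological invariant. We prove that the weight-filtered rational cohomology ring of a projective variety with arbitrary singularities is determined by the quasisymmetry class of its inner or outer metric. The homeomorphism itself preserves the filtration for projective local complete intersections, projective varieties with isolated singularities and smooth affine varieties, and on the intersection cohomology of links. An example shows that in general it does so only up to a unipotent automorphism.
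\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the metric meaning of the weight filtration on the cohomology of a complex algebraic variety. We show that the weights of a projective variety depend only on its Lipschitz geometry. We also give conditions under which a bi-Lipschitz homeomorphism preserves the filtration itself, and an example in which it does not. The proofs combine the rescaling of Lipschitz maps used by Sampaio \cite{sampaio} and Bernig and Lytchak \cite{bl} with Verdier specialisation \cite{verdier} and Saito's mixed Hodge modules \cite{saito}. Earlier work is reviewed at the end of this introduction.

Varieties are reduced but may be reducible, and cohomology has rational coefficients. Deligne \cite{hodge} constructed an increasing filtration $W_aH^k(X)$ on the cohomology of every complex variety. Its definition uses resolution of singularities, and Steenbrink and Stevens \cite{ss} showed with three-dimensional examples that it is not a topological invariant; see also \cite[Section 2]{totaro}. This leaves the problem of finding a structure on the underlying space, weaker than the complex structure, which determines the weights.

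A natural candidate is the Lipschitz structure. A connected closed subvariety $X$ of $\PP^\ell$ or $\C^\ell$ has an \textbf{outer metric}, the restriction of the Fubini-Study or Euclidean distance, and an \textbf{inner metric}, the infimum of the lengths of paths in $X$. In the theorems below the varieties $X,X'$ are connected and of positive dimension, and each carries either one of its two metrics. A homeomorphism $h\colon X\to X'$ is \textbf{quasisymmetric} \cite{tv} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\begin{equation}\label{qs}
d_{X'}(hu,hv)\leq \eta\Bigl(\frac{d_X(u,v)}{d_X(u,w)}\Bigr)\,d_{X'}(hu,hw)\qquad (u\neq w).
\end{equation}
Bi-Lipschitz maps are quasisymmetric, and so are inverses of quasisymmetric maps. We do not assume that $h$ is subanalytic or that it extends to the ambient space. Our main result is the following; Theorem \ref{global} also covers open subvarieties and relative cohomology.

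\begin{theorem}\label{main}
Let $h\colon X\to X'$ be a quasisymmetric homeomorphism of projective varieties. There is a unipotent automorphism $u$ of the graded ring $H^*(X)$ such that
\[
u\,h^*\bigl(W_aH^k(X')\bigr)=W_aH^k(X)\qquad\text{for all }a,k.
\]
In particular, the numbers $\dim\Gr^W_aH^k(X)$ and the virtual Betti numbers of $X$ are inner and outer bi-Lipschitz invariants.
\end{theorem}

In two important cases no correction is needed, see Section \ref{exact}.

\begin{theorem}\label{mainexact}
If in Theorem \ref{main} the variety $X$ is a local complete intersection or has isolated singularities, then $h^*$ preserves the weight filtration.
\end{theorem}

These global statements rest on a local one, which has a counterpart at infinity, see Section \ref{local}. Recall that the intersection cohomology of the link of a point, which is that of a small punctured neighbourhood, carries a mixed Hodge structure \cite{ds}.

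\begin{theorem}\label{mainlocal}\leavevmode
\begin{enumerate}
\item A germ of a quasisymmetric homeomorphism $(X,x)\to(X',x')$ between pure-dimensional varieties preserves the weight filtration on the intersection cohomology of the links.
\item A quasisymmetric homeomorphism between smooth closed subvarieties $X\subset\C^\ell$ and $X'\subset\C^{\ell'}$ preserves the weight filtration on cohomology.
\end{enumerate}
\end{theorem}

For an isolated singularity, the weight zero part of the cohomology of the link is the cohomology of the dual complex of a resolution (compare \cite{abw}). So the rational cohomology of the dual complex is an inner bi-Lipschitz invariant. To illustrate (2), take the products of $\C$ with a once-punctured elliptic curve and with $\C\setminus\{0,1\}$. These surfaces are diffeomorphic, but $H^1$ has weight $1$ for the first and $2$ for the second. Hence no algebraic embeddings in affine space make them bi-Lipschitz homeomorphic.

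Our last result, proved in Section \ref{example}, is that $u$ cannot be omitted from Theorem \ref{main}.

\begin{theorem}\label{mainexample}
There is a projective variety $X$ of dimension $7$ with a self-homeomorphism which is bi-Lipschitz for both metrics and does not preserve the weight filtration on $H^7(X)$.
\end{theorem}

The proofs go as follows. Rescaling $h$ at a point gives a homeomorphism of tangent cones. We show that it identifies the specialisations of corresponding sheaves once the coefficients are extended to an ultrapower of $\Q$. The weights of a stalk can be read off from the weight filtration of the specialisation. This in turn is the monodromy filtration of a nilpotent endomorphism $N$ which comes from the circle action on the cone.

The difficulty is that the limiting homeomorphism need not respect the circle actions, so we obtain two unrelated endomorphisms $N,N'$ of one perverse sheaf. The key point, Lemma \ref{drop}, is that each of them lowers the filtration of the other by two. Both filtrations are then the monodromy filtration of a generic combination $N+sN'$, so they coincide. This proves the invariance of weights on stalks, and an induction on supports gives the global results.

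\bigskip

Some parts of the weight filtration were known to be topological. McCrory \cite{mccrory} compared it with Zeeman's filtration. Weber \cite{weber} showed that for compact $X$ the subspace $W_{k-1}H^k(X)$ is the kernel of the map to intersection cohomology. Hepler \cite{hepler} described the graded piece of weight $n-1$ of $\Q_X[n]$ on parameterised spaces. We know of no earlier result on the Lipschitz invariance of all weights in arbitrary dimension, even for isolated singularities.

On the metric side, Birbrair, Neumann and Pichon \cite{bnp} classified normal surface germs for the inner metric. Invariants in higher dimensions include metric homology \cite{bb}, vanishing homology \cite{valette} and moderately discontinuous homology \cite{md}. Algebraic invariants need not be Lipschitz invariants, as the multiplicity shows \cite{bfsv}. The invariance of the tangent cone as a space is due to Sampaio \cite{sampaio} for the outer metric and to Fernandes and Sampaio \cite{fsinfinity} at infinity, and inner tangent cones were constructed in \cite{bl}. Lemma \ref{tangent} is a version of these results which keeps track of the nearby fibres. Proposition \ref{spinv} can be viewed as a sheaf-theoretic extension of the invariance of relative multiplicities \cite{fs}. Our use of $N+sN'$ is reminiscent of the theorem of Cattani and Kaplan \cite{ck} on nilpotent cones, although here there is no common variation of Hodge structure.

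\section{Monodromic sheaves on cones}

All functors on sheaves are derived, and constructible means algebraically constructible. A mixed Hodge module and its perverse sheaf are denoted by the same letter. The properties (H1)--(H4) of mixed Hodge modules which we use are stated in Appendix A.

Given a homeomorphism of two varieties, we identify their underlying spaces. We call a closed set \textbf{matched} if it is Zariski closed on both sides, and a complex \textbf{matched} if it is constructible on both sides. For a subvariety $Z$ and a constructible complex $K$, let $U(Z,K)$ be the largest open subset of $Z$ on which $K|_Z$ and the dualising complex of $Z$ have locally constant cohomology. Lemma \ref{top} shows that this is a dense Zariski open subset. It also shows that the perverse truncations and perverse subsheaves of matched objects are the same on both sides.

\begin{defn}
A \textbf{cone} is a variety $C$ with a $\C^*$-action and a finite morphism $\pi\colon C\to\C^\ell$ such that $\pi(\lambda p)=\lambda^m\pi(p)$ for some $m>0$ and $\pi^{-1}(0)$ is a single point $o$. A constructible complex on $C$ is \textbf{monodromic} if its cohomology sheaves are locally constant on the orbits.
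\end{defn}

Non-empty closed invariant subvarieties of a cone are cones. We recall Verdier's monodromy automorphism \cite{verdier}. If $K$ is monodromic, its pullback under $\C\times C\to C$, $(\theta,p)\mapsto e^{2\pi i\theta}p$, is canonically isomorphic to its pullback under the projection \cite[Proposition 2.7.8]{ks}. Thus $\lambda^*K\cong K$ for all $\lambda$, and $\theta=1$ gives an automorphism $\mu_K$ which is natural in $K$. On the stalk at $p$ it is the monodromy along the loop $e^{2\pi i\theta}p$, $0\leq\theta\leq1$.

Conversely, if $\lambda^*K\cong K$ for all $\lambda$ then $U(C,K)$ is invariant, and induction applied to its complement shows that $K$ is monodromic. The divisible group $\C^*$ acts trivially on the finite set of composition factors of a monodromic perverse sheaf $P$. Hence these factors, and so all perverse subquotients of $P$, are monodromic.

Let $\mu_P=\mu^u_P\mu^s_P$ be the Jordan decomposition in the finite-dimensional algebra $\operatorname{End}(P)$, and set
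\[
N_P=\log\mu_P^u.
\]
For any two objects this is the same polynomial in $\mu$, so $N$ commutes with all morphisms and preserves all subobjects. Being nilpotent, it vanishes on semisimple objects. It also commutes with extension of the coefficient field.

\begin{lemma}\label{contract}
Let $P$ be a monodromic mixed Hodge module on a cone $C$. Then $H^k(C,P)\cong H^k(P_o)$, and $W_{a+k}H^k(P_o)$ is the image of $H^k((W_aP)_o)$.
\end{lemma}

\begin{proof}
The first statement is \cite[Proposition 3.7.5]{ks} applied to the conic complex $\pi_*P$. By (H2), the group $H^k((W_aP)_o)$ has weights $\leq a+k$, while $H^k((P/W_aP)_o)=H^k(C,P/W_aP)$ has weights $>a+k$. The second statement follows from the long exact sequence.
\end{proof}

The next lemma controls the monodromy of a second circle action, which need not be algebraic on $C$.

\begin{lemma}\label{drop}
Let $P$ be a monodromic mixed Hodge module on a cone $C$. Let $g\colon C\to C'$ be a homeomorphism onto a cone such that $g_*P$ is constructible and monodromic, and let $N'$ be the endomorphism of the perverse sheaf $P$ given by $N_{g_*P}$. Then $N'W_aP\subset W_{a-2}P$ for all $a$.
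\end{lemma}

\begin{proof}
By Lemma \ref{top}, every subquotient of $P$ is perverse and monodromic on both sides. So $N'$ preserves $W$ and vanishes on the semisimple objects $\Gr^W_aP$. We must show that the induced map $\Gr^W_aP\to\Gr^W_{a-1}P$ is zero. It respects the decomposition by strict support. Fix an irreducible subvariety $V$, and let $\nu\colon A\to B$ be the induced map between the summands with strict support $V$, which we may assume non-zero. There is a subquotient $E$ of the mixed Hodge module $P$ with
\begin{equation}\label{ext}
0\to B\to E\to A\to0,
\end{equation}
and $N'$ acts on $E$ through $\nu$. The set $V$ is a cone for both structures. If it is a point then $\nu=0$. Otherwise let $U=U(V,A\oplus B)$, which is connected and invariant under both actions. As $B$ has no subobject with smaller support, it suffices to show that $\nu|_U=0$.

On $U$ we drop the shift and regard \eqref{ext} as an extension of local systems, with class $\xi\in H^1(U,A^\vee\otimes B)$. Let $U_0$ be the smooth locus of $U$ for the first structure; by Lemma \ref{top}, $\pi_1(U_0)\to\pi_1(U)$ is onto. On $U_0$ the local system $A^\vee\otimes B$ is a polarisable variation of Hodge structure of weight $-1$. By (H3), $I=H^0(U,A^\vee\otimes B)$ is a Hodge structure of weight $-1$, and the equivariant projection $\Pi$ onto $I$ is a morphism of variations. Put $\bar\xi=\Pi\xi\in H^1(U)\otimes I$.

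Choose $p\in U$ which is smooth for the second structure, and let $\gamma'$ be the loop through $p$ of the second circle action. We claim that
\begin{equation}\label{period}
\bar\xi(\gamma')=\pm\nu\in I.
\end{equation}
Choose a splitting $E_p=B_p\oplus A_p$ invariant under the semisimple part of the monodromy along $\gamma'$. Then $\gamma\in\pi_1(U,p)$ acts as
\[
\begin{pmatrix}1&c(\gamma)\\0&1\end{pmatrix}
\begin{pmatrix}\gamma_B&0\\0&\gamma_A\end{pmatrix},
\]
where $c$ is a cocycle representing $\pm\xi$. For $\gamma=\gamma'$ this is the Jordan decomposition, so $c(\gamma')=\nu$. Since $\nu\in I$, this gives \eqref{period}.

Next we locate $\bar\xi$ using the first structure. The class $\xi|_{U_0}$ is the image of $\mathrm{id}_A$ under the connecting map $H^0(U_0,A^\vee\otimes A)\to H^1(U_0,A^\vee\otimes B)$, a morphism of mixed Hodge structures. Hence it lies in $W_0$, and so $\bar\xi|_{U_0}\in W_1H^1(U_0)\otimes I$. Let $i$ be the inclusion of $V\setminus U_0$. In the exact sequence
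\[
IH^1(V)\to H^1(U_0)\to H^2\bigl(V\setminus U_0,\,i^!\IC_V[-\dim V]\bigr)
\]
the last term has weights $\geq2$ by (H2), so $W_1H^1(U_0)$ comes from $IH^1(V)$. The first map factors through $IH^1(U)=H^1(U)$, which injects into $H^1(U_0)$. Therefore $\bar\xi$ lies in the image of $IH^1(V)\otimes I$.

This image is the same for both structures, because $\IC_V$ is the intermediate extension of a constant sheaf on $U$ on both sides. For the second structure $IH^1(V)$ is pure of weight $1$ by Lemma \ref{contract}. The orbit map of $p$ is an algebraic map from $\C^*$ to the smooth locus of $U$, and $H^1(\C^*)$ is pure of weight $2$. So the pullback $IH^1(V)\to H^1(\C^*)$ is zero. Thus $\bar\xi(\gamma')=0$, and $\nu=0$ by \eqref{period}.
\end{proof}

Let $L$ be a finite increasing filtration on an object of an abelian category and $N$ a nilpotent endomorphism preserving it. By \cite[Proposition 1.6.13]{weil} there is at most one finite increasing filtration $W$ such that
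\begin{equation}\label{rel}
NW_a\subset W_{a-2},\qquad N^b\colon\Gr^W_{j+b}\Gr^L_j\xrightarrow{\ \sim\ }\Gr^W_{j-b}\Gr^L_j\qquad(b\geq0).
\end{equation}
It is called the \textbf{monodromy filtration of $N$ relative to $L$}.

\begin{proposition}\label{rigid}
Let $P,P'$ be monodromic mixed Hodge modules on cones $C,C'$ whose weight filtrations $W,W'$ are the monodromy filtrations of $N_P,N_{P'}$ relative to filtrations $L,L'$. Let $g\colon C\to C'$ be a homeomorphism and $\F\supset\Q$ a field. Then any isomorphism $\Phi\colon g_*P\otimes\F\to P'\otimes\F$ which carries $L$ to $L'$ also carries $W$ to $W'$.
\end{proposition}

\begin{proof}
A sheaf of $\Q$-vector spaces is locally constant of finite rank if it becomes so over $\F$. Hence $g_*P$ and $g^{-1}_*P'$ are constructible and monodromic. Using $\Phi$ and Lemma \ref{top}, we regard $L=L'$, $W$, $W'$, $N=N_P$ and $N'=N_{P'}$ as data on the perverse sheaf $P\otimes\F$. By naturality of $\mu$ and Lemma \ref{drop}, applied to $g$ and to $g^{-1}$, both $N$ and $N'$ lower both $W$ and $W'$ by two. They also preserve $L$.

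For $s\in\Q$ consider the map induced by $(N+sN')^b$ on the graded pieces in \eqref{rel}. Its composite with the inverse of $N^b$ is a polynomial in $s$ with values in a finite-dimensional algebra, and equals $1$ at $s=0$. It is therefore invertible for all but finitely many $s$. So for all but finitely many $s$, the filtration $W$ is the monodromy filtration of $N+sN'$ relative to $L$. Writing $N+sN'=s(N'+s^{-1}N)$ shows the same for $W'$. By uniqueness, $W=W'$.
\end{proof}

\section{Deformation space}

Let $X\subset\C^\ell$ be a connected closed subvariety of positive dimension containing $0$. We treat together the \textbf{local case}, in which we magnify $X$ at $0$, and the \textbf{case at infinity}, in which we shrink it. We use two facts from semialgebraic geometry.
\begin{enumerate}
\item[(S1)] There are constants $m$ and $\Lambda$ such that for every closed ball $B$, of any radius $\rho$, the set $X\cap B$ has at most $m$ components, and two points of the same component are joined in it by a path of length at most $\Lambda\rho$ \cite[Chapter 4]{yc}, \cite{dk}.
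\item[(S2)] The set $X\cap B_\rho(0)$ is connected for all small and all large $\rho$, by the conic structure at $0$ and at infinity.
\end{enumerate}

Let $e$ be an integer, positive in the local case and negative at infinity, and let $\X_e$ be the closure of the image of
\[
X\times\C^*\to\C^\ell\times\C,\qquad(z,t)\mapsto(t^{-e}z,t).
\]
For the outer metric we take $|e|=1$ and $\X=\X_e$. For the inner metric we take $|e|=m!$, and let $\X$ be the spectrum of the integral closure of $\mathcal O(\X_e)$ in $\mathcal O(\X_e)[1/t]$. In both cases $\X$ has a finite morphism $\pi$ to $\C^\ell\times\C$, and $X\times\C^*$ is the dense complement of $C=\{t=0\}$. We write $j\colon X\times\C^*\to\X$ for the inclusion and $q\colon X\times\C^*\to X$ for the projection. The action $\lambda(z,t)=(z,\lambda^{-\operatorname{sgn}e}t)$ extends to $\X$ and multiplies the coordinates of $\C^\ell$ by $\lambda^{|e|}$.

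For $y\in\C^\ell$ and $0<\delta\ll\epsilon\ll1$, the set $\pi^{-1}(B_\epsilon(y)\times\{|t|<\delta\})$ is a disjoint union of neighbourhoods $\mathcal N_p$ of the points $p$ over $(y,0)$. By the Milnor-L\^e fibration theorem \cite{le}, $t$ is a stratified locally trivial fibration on $\mathcal N_p\setminus C$. Its fibres $F_{p,t}$ are non-empty, and they partition $X\cap t^eB_\epsilon(y)$ into unions of components. By (S2) there is only one point $o$ over $(0,0)$, so $C$ is a cone.

\begin{lemma}\label{metric}
Let $t_\nu\to0$ be positive numbers and put $r_\nu=t_\nu^e$.
\begin{enumerate}
\item Every point of $C$ is the limit of a sequence $(u_\nu,t_\nu)$ with $u_\nu\in X$.
\item A sequence $(u_\nu,t_\nu)$ is relatively compact in $\X$ if and only if $d_X(0,u_\nu)=O(r_\nu)$.
\item If $(u_\nu,t_\nu)\to p_1$ and $(v_\nu,t_\nu)\to p_2$, then $p_1=p_2$ if and only if $d_X(u_\nu,v_\nu)/r_\nu\to0$.
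\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because the fibres $F_{p,t}$ are non-empty. As $\pi$ is proper, relative compactness means $|u_\nu|=O(r_\nu)$, and (2) follows from (S1) and (S2). Part (3) is clear for the outer metric, so consider the inner metric.

We first show that $F_{p,t}$ is connected. Integral closure commutes with \'etale base change \cite[Tag 03GG]{stacks}. So on a scheme \'etale over $\X$, every idempotent function defined for $t\neq0$ extends across $t=0$. This says that $R^0j_*(\mathbb Z/2)=\mathbb Z/2$ in the \'etale topology, and hence in the classical topology by the comparison theorem. Thus $\mathcal N_p\setminus C$ is connected, and the monodromy permutes the components of $F_{p,t}$ transitively. On the other hand, the fibration with fibres $X\cap t^eB_\epsilon(y)$ is pulled back under $t\mapsto t^{m!}$, and its fibres have at most $m$ components. So the monodromy fixes each component, and $F_{p,t}$ is connected.

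If $p_1=p_2$ then for every small $\epsilon$ the points $u_\nu,v_\nu$ eventually lie in $F_{p_1,t_\nu}$, and $d_X(u_\nu,v_\nu)\leq\Lambda\epsilon r_\nu$ by (S1). If $\pi(p_1)\neq\pi(p_2)$ then $|u_\nu-v_\nu|/r_\nu$ has a positive limit. Finally, suppose $p_1\neq p_2$ both lie over $(y,0)$. Then $u_\nu,v_\nu$ eventually lie in different components of $X\cap r_\nu B_\epsilon(y)$, within $\epsilon r_\nu/2$ of the centre. A path joining them must leave this ball, so $d_X(u_\nu,v_\nu)\geq\epsilon r_\nu$.
\end{proof}

The \textbf{specialisation} of a constructible complex $K$ on $X$ is the complex of nearby cycles
\[
\Spe K=\psi_t(q^*K).
\]
It is the restriction to $C$ of the direct image of $q^*K$ from $X\times(0,\infty)$, and its stalk cohomology at $p$ is $H^k(F_{p,t},K)$. We write $\mathbb H^k(K)$ for $H^k(K_0)$ in the local case and for $H^k(X,K)$ at infinity. By the conic structure, restriction to $F_{o,t}=X\cap t^eB_\epsilon(0)$ is an isomorphism
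\begin{equation}\label{sigma}
\sigma\colon\mathbb H^k(K)\to H^k((\Spe K)_o).
\end{equation}
The following lemma is standard for the usual tangent cone \cite{verdier}, \cite{saito}.

\begin{lemma}\label{sp}
Let $M$ be a mixed Hodge module on $X$. Then $\Spe M$ is a monodromic mixed Hodge module, and its weight filtration is the monodromy filtration of $N_{\Spe M}$ relative to $L_a=\Spe W_aM$. Moreover, $\sigma$ is an isomorphism of mixed Hodge structures.
\end{lemma}

\begin{proof}
The mixed Hodge module $q^*M[1]$ has $W_{a+1}=q^*W_aM[1]$. By (H4), $\Spe M$ is a mixed Hodge module whose weight filtration is the monodromy filtration of $\log T^u$ relative to $L$, where $T$ is the monodromy of the nearby cycles.

To compare $T$ with $\mu$, consider the space $\{(p,\zeta)\in\X\times S^1:t(p)=|t(p)|\zeta\}$, in which $X\times\C^*$ is the complement of $C\times S^1$. Let $\tilde M$ be the restriction to $C\times S^1$ of the direct image of $q^*M$. By the fibration theorem, $\tilde M$ restricts to $\Spe M$ on $C\times\{1\}$ and is locally constant along $S^1$, with monodromy $T$. It is also equivariant for $\C^*$, which acts on $C$ and rotates $S^1$ with speed $\pm1$. Hence $\Spe M$ is monodromic. Transport around an orbit of the unit circle in $C\times S^1$ is the identity, so $\mu=T^{\pm1}$ and $N_{\Spe M}=\pm\log T^u$.

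In the local case $q$ extends to a morphism $\X\to X$ sending $o$ to $0$. So in both cases pullback defines a morphism of mixed Hodge structures $\mathbb H^k(M)\to H^k((j_*q^*M)_o)$. The map $\sigma$ is its composite with the morphism to the nearby cycles in (H4).
\end{proof}

\section{Tangent maps}

Let $X,X'$ be as in the previous section, both in the local case or both at infinity, and mark the objects attached to $X'$ with a prime. Let $h\colon\Omega\to\Omega'$ be a quasisymmetric homeomorphism with $h(0)=0$. Here $\Omega,\Omega'$ are open neighbourhoods of $0$ in the local case, and are $X,X'$ at infinity.

\begin{lemma}\label{tangent}
There are strictly decreasing sequences $t_\nu,t'_\nu\to0$ and a homeomorphism $g\colon C\to C'$ with $g(o)=o'$ such that $g$ and the maps $(u,t_\nu)\mapsto(hu,t'_\nu)$ form a homeomorphism
\[
\Y:=C\cup\bigcup_\nu\Omega\times\{t_\nu\}\longrightarrow\Y':=C'\cup\bigcup_\nu\Omega'\times\{t'_\nu\}.
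\]
\end{lemma}

\begin{proof}
Choose $a_\nu\in\Omega\setminus\{0\}$ tending to $0$ or to infinity, according to the case. Put $r_\nu=d_X(0,a_\nu)$ and $r'_\nu=d_{X'}(0,ha_\nu)$, and define $t_\nu=r_\nu^{1/e}$ and $t'_\nu=(r'_\nu)^{1/e'}$. These tend to $0$, and we may assume that they decrease strictly. We claim that
\begin{enumerate}
\item[(a)] if $d_X(0,u_\nu)=O(r_\nu)$, then $d_{X'}(0,hu_\nu)=O(r'_\nu)$;
\item[(b)] if in addition $d_X(u_\nu,v_\nu)/r_\nu\to0$, then $d_{X'}(hu_\nu,hv_\nu)/r'_\nu\to0$.
\end{enumerate}
For (a), apply \eqref{qs} to $(0,u_\nu,a_\nu)$. For (b), apply it to $(u_\nu,v_\nu,w_\nu)$, where $w_\nu\in\{0,a_\nu\}$ satisfies $d_X(u_\nu,w_\nu)\geq r_\nu/2$, and use (a). The same statements hold for $h^{-1}$.

Let $\Gamma_\nu\subset\X\times\X'$ be the graph of $(u,t_\nu)\mapsto(hu,t'_\nu)$. After passing to a subsequence, the $\Gamma_\nu$ converge in the sense of Kuratowski to a set $\Gamma\subset C\times C'$. Thus every point of $\Gamma$ is the limit of a sequence of points of $\Gamma_\nu$, and every limit along a subsequence lies in $\Gamma$. By (a) and parts (1) and (2) of Lemma \ref{metric}, $\Gamma$ projects onto $C$. By (b) and part (3), this projection is injective. By symmetry, $\Gamma$ is the graph of a bijection $g$. Taking $u=0$ gives $g(o)=o'$.

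If a sequence in $\Y\setminus C$ tends to $p\in C$, its image is relatively compact by (a), and its only cluster point is $g(p)$. As $\Y\setminus C$ is dense in the metrisable space $\Y$, a diagonal argument shows that $\Y\to\Y'$ is continuous at $p$. Continuity elsewhere is clear, and the same argument applies to the inverse.
\end{proof}

The maps induced by $h$ on the cohomology of the fibres $F_{p,t_\nu}$ need not converge as $\nu\to\infty$, so we enlarge the coefficients. Let $R=\Q^{\mathbb N}$, and let $\F$ be its quotient by a maximal ideal containing the finitely supported sequences. As $R$ is a product of fields, every $R$-module is flat.

\begin{proposition}\label{spinv}
Let $K,K'$ be constructible complexes on $X,X'$ and let $\phi\colon h_*(K|_\Omega)\to K'|_{\Omega'}$ be an isomorphism. There is an isomorphism
\[
\Phi\colon g_*\Spe K\otimes\F\to\Spe K'\otimes\F,
\]
natural in $(K,K',\phi)$. Its stalk at the vertex corresponds under \eqref{sigma} to the map $\mathbb H^k(K)\otimes\F\to\mathbb H^k(K')\otimes\F$ induced by $\phi$.
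\end{proposition}

\begin{proof}
The pullback of $K$ to $\Y\setminus C$ is a complex of $R$-modules, with $R$ acting on $\Omega\times\{t_\nu\}$ through its $\nu$th factor. Let $\iota\colon\Y\setminus C\to\Y$ be the inclusion and put
\[
\Psi K=(\iota_*q^*K)|_C\otimes_R\F.
\]
This depends only on $K|_\Omega$ and the topology of $\Y$. So Lemma \ref{tangent} and $\phi$ give a natural isomorphism $g_*\Psi K\cong\Psi K'$.

Restriction from $X\times(0,\infty)$ to $\Y\setminus C$ gives a natural morphism $\Spe K\otimes\F\to\Psi K$. The stalk cohomology of $\Psi K$ at $p$ is the direct limit, over the neighbourhoods $\mathcal N_p$, of
\[
\Bigl(\prod_{t_\nu<\delta}H^k(F_{p,t_\nu},K)\Bigr)\otimes_R\F.
\]
Restriction identifies each factor with the finite-dimensional space $H^k((\Spe K)_p)$, so this group is $H^k((\Spe K)_p)\otimes\F$. Hence $\Spe K\otimes\F\cong\Psi K$. The same holds for $K'$, and this defines $\Phi$. Finally, the composite of $\sigma$ with the map to $H^k((\Psi K)_o)$ is pullback along $\Y\setminus C\to\Omega$, which commutes with $h$.
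\end{proof}

\section{Links and affine varieties}\label{local}

We keep the notation of the previous section.

\begin{theorem}\label{stalk}
Let $M,M'$ be mixed Hodge modules on $X,X'$, and let $\phi\colon h_*(M|_\Omega)\to M'|_{\Omega'}$ be an isomorphism of the underlying complexes which carries each $W_aM$ to $W_aM'$. Then the induced isomorphisms $\mathbb H^k(M)\to\mathbb H^k(M')$ preserve the weight filtrations.
\end{theorem}

\begin{proof}
By naturality, the isomorphism $\Phi$ of Proposition \ref{spinv} carries $\Spe W_aM\otimes\F$ to $\Spe W_aM'\otimes\F$. By Lemma \ref{sp} and Proposition \ref{rigid}, it carries $W_a\Spe M\otimes\F$ to $W_a\Spe M'\otimes\F$. By Lemma \ref{contract}, it preserves the weight filtration on the stalk cohomology at the vertex. As $\sigma$ and $\sigma'$ are isomorphisms of mixed Hodge structures, the conclusion holds after tensoring with $\F$, and therefore over $\Q$.
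\end{proof}

\begin{proof}[Proof of Theorem \ref{mainlocal}]
Let $n=\dim X$. For (2), translate so that $0\in X$ and $h(0)=0$, and apply Theorem \ref{stalk} at infinity to the pure modules $\Q_X[n]$ and $\Q_{X'}[n]$.

For (1), choose affine charts centred at $x$ and $x'$. On a bounded part of a chart the Euclidean and Fubini-Study metrics are comparable. By (S1) and (S2), points near the centre are joined by short paths, so the corresponding inner metrics are also comparable near the centre. Thus we are in the local case. By topological invariance \cite{gm}, $h$ identifies the intersection complexes, which are pure of weight $n$. Theorem \ref{stalk}, applied to these modules and to their duals, shows that $h$ preserves weights on the cohomology of $i_x^*\IC_X$ and $i_x^!\IC_X$. The $k$th intersection cohomology group of the link is $H^{k-n}(i_x^*\IC_X)$ for $k<n$ and $H^{k-n+1}(i_x^!\IC_X)$ for $k\geq n$. These identifications are topological and respect the mixed Hodge structures \cite{ds}.
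\end{proof}

\section{Projective varieties}

Let $h\colon X\to X'$ be a quasisymmetric homeomorphism of projective varieties, and use it to identify the two spaces. For a locally closed set $Z$, let $K_Z$ be the restriction of $K$ to $Z$ extended by zero.

A \textbf{pair of complexes} $\mathbf K=(K,K',\phi)$ consists of a bounded complex of mixed Hodge modules for each of the two algebraic structures and an isomorphism $\phi$ of the underlying constructible complexes. Morphisms are pairs of morphisms compatible with $\phi$. Pairs of modules and pairs of mixed Hodge structures are defined in the same way. They form abelian categories, by Lemma \ref{top}. The same lemma shows that perverse truncation acts on pairs. So do duality, restriction to matched sets or their complements, and the various extensions from such sets.

Short exact sequences, perverse truncations and the triangles $\mathbf K_{X\setminus Z}\to\mathbf K\to\mathbf K_Z$ for matched $Z$ give distinguished triangles on the two sides with the same underlying triangle. Their long exact sequences of perverse, stalk or global cohomology are therefore exact sequences of pairs.

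\begin{defn}
A pair of modules or of mixed Hodge structures is \textbf{strict} if $\phi$ identifies the two weight filtrations. It is \textbf{balanced} if it is a finite iterated extension of strict pairs. A pair of complexes is balanced if all its perverse cohomology objects are.
\end{defn}

The weight filtration of a subobject or quotient is the induced one, so subquotients of strict pairs are strict. Hence balanced pairs are closed under subquotients and extensions. In particular, if two terms of one of the above triangles are balanced then so is the third. Duality preserves both properties. A pair is balanced exactly when it has a finite filtration by subpairs whose graded pieces are pure of the same weight on both sides.

\begin{lemma}\label{strict}
If $\mathbf M$ is a strict pair of modules on $X$, then $H^k(\mathbf M_x)$ and $H^k(X,\mathbf M)$ are strict for all $x$ and $k$. If $\mathbf K$ is a balanced pair of complexes, then $H^k(X,\mathbf K)$ is balanced.
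\end{lemma}

\begin{proof}
For the stalks, apply Theorem \ref{stalk} in affine charts as in the proof of Theorem \ref{mainlocal}. As $X$ is compact, (H2) shows that $H^k(X,W_aM)$ has weights $\leq a+k$ and that $H^k(X,M/W_aM)$ has weights $>a+k$. So on both sides $W_{a+k}H^k(X,M)$ is the image of $H^k(X,W_aM)$. The last statement follows from the long exact sequences.
\end{proof}

\begin{proposition}\label{balanced}
If all stalk cohomology groups of a pair of complexes $\mathbf K$ are strict, then $\mathbf K$ is balanced.
\end{proposition}

\begin{proof}
We use induction on the dimension of the support $Z$ of $\mathbf K$, which is matched. Let $U=U(Z,K)$, with inclusion $\iota\colon U\to X$, and let $Z_1=Z\setminus U$. The pair $\mathbf K_{Z_1}$ has strict stalks, so it is balanced by induction. It remains to treat $\mathbf K_U=\iota_!\iota^*\mathbf K$.

Let $\mathbf B$ be the restriction of $\pH^k\iota^*\mathbf K$ to a component of $U$, of dimension $d$. By Lemma \ref{top}, $B$ and the steps of its two weight filtrations are local systems shifted by $d$. Choose a point $x$ of this component which is smooth in $U$ on both sides. Then $H^{-d}(\mathbf B_x)=H^{k-d}(\mathbf K_x)$ is strict. By (H3) the two filtrations of $B$ have the same fibre at $x$, so $\mathbf B$ is strict.

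It therefore suffices to show that $\iota_!\mathbf G$ is balanced when $\mathbf G$ is a pair of modules on $U$ which is pure of the same weight on both sides. The intermediate extension $\mathbf I=\iota_{!*}\mathbf G$ is also pure of that weight on both sides, hence strict. By Lemma \ref{strict} it has strict stalks, so $\mathbf I_{Z_1}$ is balanced by induction. The triangle $\iota_!\mathbf G\to\mathbf I\to\mathbf I_{Z_1}$ completes the proof.
\end{proof}

\begin{lemma}\label{open}
Let $Z$ be matched and let $j$ be the inclusion of $X\setminus Z$. If $\mathbf K$ is balanced, then so are $j_!j^*\mathbf K$ and $j_*j^*\mathbf K$.
\end{lemma}

\begin{proof}
For $j_!j^*$ we may assume that $\mathbf K$ is a strict pair of modules. Then $j_!j^*\mathbf K$ has strict stalks by Lemma \ref{strict}, and Proposition \ref{balanced} applies. The statement for $j_*j^*$ follows by duality.
\end{proof}

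Theorem \ref{main} is the case $Y=Z=\varnothing$ of the next result.

\begin{theorem}\label{global}
Let $Y,Z\subset X$ be closed subvarieties whose images under $h$ are closed subvarieties of $X'$. Let $W,W'$ be the two weight filtrations on $H=H^*(X\setminus Z,Y\setminus Z)$. There is a unipotent automorphism $u$ of the graded $\Q$-algebra $H$ such that $uW'=W$.
\end{theorem}

\begin{proof}
The stalks of $\Q_{X\setminus Y}$ are zero or pure of weight $0$ on both sides, so this pair is balanced. By Lemmas \ref{open} and \ref{strict}, each $H^k=H^k(X,j_*j^*\Q_{X\setminus Y})$ is balanced. Choose a filtration $E$ of each $H^k$ by subpairs whose graded pieces are pure of the same weight on both sides. Let $G$ be the algebraic group of graded algebra automorphisms of $H$ which preserve $E$ and act trivially on $\Gr^EH$. It is a unipotent group over $\Q$.

Deligne's bigrading $\bigoplus I^{p,q}$ of a mixed Hodge structure splits $W$, is functorial and is compatible with tensor products. Let $w(\lambda)$ act on $H\otimes\C$ as $\lambda^{p+q}$ on $I^{p,q}$, and define $w'(\lambda)$ in the same way for the second structure. The cup product is a morphism of mixed Hodge structures, so these are algebra automorphisms. They preserve $E$ and have the same action on $\Gr^EH$. Hence the images of $w$ and $w'$ are maximal tori of the connected solvable group $G(\C)\,w(\C^*)$, and so they are conjugate by some $u\in G(\C)$. Comparing the actions on $\Gr^EH$ gives $uw'u^{-1}=w$, and therefore $uW'=W$ over $\C$.

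The variety $\{u\in G:uW'=W\}$ is thus a torsor over $\Q$ under the stabiliser of $W'$ in $G$. Torsors under unipotent groups in characteristic zero are trivial, so it has a rational point.
\end{proof}

\section{Local complete intersections and isolated singularities}\label{exact}

We keep the notation of the previous section. If $X$ is a local complete intersection of dimension $n$, then $\Q_X[n]$ is perverse \cite[Section 5.1]{dimca}. So the first case of Theorem \ref{mainexact} is contained in the following.

\begin{theorem}\label{perverse}
Let $Y$ be matched and suppose that $M=\Q_{X\setminus Y}[n]$ is perverse. Then the corresponding pair $\mathbf M$ is strict, and $h$ preserves the weight filtration on $H^*(X,Y)$.
\end{theorem}

\begin{proof}
Suppose that $\mathbf M$ is not strict, and let $a$ be the largest integer for which the perverse subsheaves $W_a,W'_a$ of $M$ differ. The support $Z$ of $(W_a+W'_a)/(W_a\cap W'_a)$ is non-empty and matched. Near a point of $X\setminus Y$ which is smooth on both sides, $M$ is pure of weight $n$ on both sides. Such points are dense in the support of $M$, so $d=\dim Z<n$.

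Let $j$ be the inclusion of $X\setminus Z$ and put
\[
M^-=\operatorname{im}\bigl(\pH^0j_!j^*W_a\to M\bigr),\qquad
M^+=\ker\bigl(M\to\pH^0j_*j^*(M/W_a)\bigr).
\]
These depend only on $j^*W_a=j^*W'_a$, so they underlie subpairs of $\mathbf M$, and both $W_a$ and $W'_a$ lie between them. The pair $\mathbf M/\mathbf M^+$ is strict, since its two filtrations vanish in indices $\leq a$ and agree in indices $>a$. The pair $\mathbf B=\mathbf M^+/\mathbf M^-$ is supported on $Z$.

Choose a point $x$ in a $d$-dimensional component of $U(Z,B)$ at which $Z$ is smooth on both sides. Since $M^-$ is perverse, we may also require that $H^{1-d}(M^-_x)=0$. We have $H^{-d}(M_x)=0$ because $d<n$. So both maps in
\[
H^{-d-1}\bigl((\mathbf M/\mathbf M^+)_x\bigr)\to H^{-d}(\mathbf M^+_x)\to H^{-d}(\mathbf B_x)
\]
are surjective. The first term is strict by Lemma \ref{strict}, and hence so is the last. By (H3), the shifted local systems $W_a/M^-$ and $W'_a/M^-$ have the same fibre at $x$. So $W_a=W'_a$ near $x$, which contradicts $x\in Z$. Thus $\mathbf M$ is strict, and Lemma \ref{strict} gives the last statement.
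\end{proof}

\begin{proof}[Proof of Theorem \ref{mainexact} for isolated singularities]
The singular set $\Sigma$ of $X$ is finite, hence matched. Let $\mathbf I=\bigoplus_V\IC_V[-\dim V]$, where $V$ runs over the irreducible components of $X$. This is a sum of shifts of strict pairs, and it is pure of weight $0$ on both sides. The natural morphism $\Q_X\to\mathbf I$ is an isomorphism over the topological manifold $X\setminus\Sigma$. So there is an exact sequence of pairs
\[
\bigoplus_{x\in\Sigma}H^{k-1}(\mathbf I_x)\to H^k(X,\Sigma)\to H^k(X,\mathbf I).
\]
The first term is strict with weights $\leq k-1$, and the last is pure of weight $k$. Hence on both sides $W_aH^k(X,\Sigma)$ is the image of $W_a$ of the first term if $a<k$, and the whole group if $a\geq k$. So $H^k(X,\Sigma)$ is strict. For $k\geq1$ it surjects onto $H^k(X)$, and $H^0(X)$ is pure of weight $0$.
\end{proof}

\section{A homeomorphism which raises weights}\label{example}

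To prove Theorem \ref{mainexample} we twist a family of quadrics over a torus. The twist is supported in a region which shrinks at the boundary of the torus, and this makes it Lipschitz.

Let $Q=\{y\in\C^5:\sum y_i^2=1\}$. It is diffeomorphic to $TS^4$, with the real sphere as zero section, and $SO(5)$ acts on it. Let $SO(4)$ be the stabiliser of the basis vector $e_5$ and put $Q^\circ=Q\setminus\{\pm e_5\}$. By lifting through the bundle $SO(5)\to S^4$, $A\mapsto A^{-1}e_5$, choose a smooth map $\kappa\colon(D^4,S^3)\to(SO(5),SO(4))$ such that
\begin{equation}\label{degree}
D^4/S^3\to S^4,\qquad\xi\mapsto\kappa(\xi)^{-1}e_5
\end{equation}
has degree one. Choose also a smooth map $\beta\colon(S^1)^3\to S^3$ of degree one. As $\kappa\circ\beta$ is null-homotopic in $SO(5)$, there is a smooth map $A\colon(S^1)^3\times[0,\infty)\to SO(5)$ with
\[
A(\theta,\rho)=\kappa(\beta(\theta))\quad(\rho\leq2),\qquad A(\theta,\rho)=1\quad(\rho\geq3).
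\]

On $\PP^3$ take the section $s=z_0z_1z_2z_3$ of $\mathcal O(4)$. Let $T=\{s\neq0\}=(\C^*)^3$, and let $\theta\colon T\to(S^1)^3$ be the argument. Let $P$ be the projective completion of the vector bundle $\mathcal O(4)\otimes\C^5$, and let $\mathcal Q\subset P$ be the closure of $\{(z,y):\sum y_i^2=s(z)^2\}$. The coordinates $(z,y/s)$ identify a Zariski open subset $U\subset\mathcal Q$ with $T\times Q^\circ$. Define $h\colon P\to P$ by
\[
h(z,y)=\bigl(z,\,A(\theta(z),|y/s|)\,y\bigr)\qquad\text{if }s\neq0\text{ and }|y/s|<3,
\]
and as the identity elsewhere.

\begin{lemma}\label{twistlip}
The map $h$ is a bi-Lipschitz homeomorphism of $P$ which preserves $\mathcal Q$ and $U$.
\end{lemma}

\begin{proof}
The map preserves $z$, $|y|$ and $\sum y_i^2$, and fixes the sections $y=\pm se_5$. Its inverse is given by the same formula with $A^{-1}$. Both maps are continuous, and smooth away from the subvariety $\{s=0,\,y=0\}$. Over a bounded part of a standard affine chart we have $|d\theta|\leq c/|s|$. On the region $2\leq|y/s|\leq3$ the differential of $|y/s|$ satisfies a bound of the same form. As $|y|\leq3|s|$ wherever $A\neq1$, the derivatives of $h$ and $h^{-1}$ are bounded. Removing a proper subvariety does not change the path metric of $P$, so both maps are Lipschitz.
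\end{proof}

\begin{lemma}\label{twistweight}
The map $h$ does not preserve the weight filtration on $H^7(U)$ or on $H^7_c(U)$.
\end{lemma}

\begin{proof}
The reduced cohomology of $Q^\circ$ consists of $H^4(Q^\circ)=H^4(Q)$, of weight at least $4$, and $H^7(Q^\circ)=H^8(Q,Q^\circ)=\Q(-4)^2$. Since $H^3(T)$ has weight $6$, the K\"unneth formula gives
\begin{equation}\label{w8}
W_8H^7(U)=\mathrm{pr}^*H^7(Q^\circ),
\end{equation}
where $\mathrm{pr}\colon U\to Q^\circ$ is the projection. Let $S\subset Q^\circ\cap\{|y|<2\}$ be a small generic perturbation of the real sphere, and let $c\in H_7(U)$ be the class of $(S^1)^3\times S$. Then $\mathrm{pr}_*c=0$, so $c$ annihilates \eqref{w8}.

As $\beta$ has degree one, $\mathrm{pr}_*h_*c$ is the boundary of the class in $H_8(Q,Q^\circ)$ given by
\[
f\colon D^4\times S\to Q,\qquad f(\xi,y)=\kappa(\xi)y.
\]
The equation $f(\xi,y)=e_5$ means $y=\kappa(\xi)^{-1}e_5$, and each $\kappa(\xi)$ preserves the orientation of $Q$. So up to sign, the degree of $f$ over $e_5$ is the intersection number of $S$ with the cycle \eqref{degree}. This is the self-intersection number $\pm2$ of the zero section of $TS^4$. The boundary map $H_8(Q,Q^\circ)\to H_7(Q^\circ)$ is injective, so $\mathrm{pr}_*h_*c\neq0$. Hence $h_*c$ does not annihilate \eqref{w8}, and $h^*$ does not preserve $W_8H^7(U)$. The statement for $H^7_c(U)$ follows by Poincar\'e duality on the smooth connected $7$-fold $U$.
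\end{proof}

\begin{proof}[Proof of Theorem \ref{mainexample}]
Let $Y=\mathcal Q\setminus U$ and define
\[
X=(\mathcal Q\times\{0,\infty\})\cup(Y\times\PP^1)\subset P\times\PP^1.
\]
By Lemma \ref{twistlip}, $h\times\mathrm{id}$ is a self-homeomorphism of $X$ which is bi-Lipschitz for both metrics. Let $X_1=X\setminus(U\times\{0\})$. The projection retracts $X_1$ onto $\mathcal Q\times\{\infty\}$, so
\[
H^*(X_1)=H^*(\mathcal Q)\oplus H^*_c(Y\times\C).
\]
Classes in the first summand extend to $X$ by pullback. Those in the second extend by zero, because $H^*_c(Y\times\C^*)\to H^*_c(Y\times\C)$ is onto and $Y\times\C^*$ is open in $X$. So $H^*(X)\to H^*(X_1)$ is onto, and $H^7_c(U)\to H^7(X)$ is an injective morphism of mixed Hodge structures. It intertwines $h$ with $h\times\mathrm{id}$, and Lemma \ref{twistweight} completes the proof.
\end{proof}

\section*{Appendix}
\setcounter{subsection}{0}
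\setcounter{theorem}{0}
\renewcommand{\thesubsection}{\Alph{subsection}}
\renewcommand{\thetheorem}{\thesubsection.\arabic{theorem}}

\subsection{Mixed Hodge modules}

We use the following standard results, for which we refer to \cite{saito} and \cite{ps}.

\begin{enumerate}
\item[(H1)] Mixed Hodge modules on a variety form an abelian category with a faithful exact functor to rational perverse sheaves. Each has a finite weight filtration $W$, and morphisms are strictly compatible with $W$. Pure modules decompose by strict support and have semisimple perverse sheaves. Intermediate extension preserves purity and weight. The constant sheaf, the six operations and duality lift to the bounded derived category. For irreducible $V$, the module $\IC_V$ is pure of weight $\dim V$ and the morphism $\Q_V[\dim V]\to\IC_V$ lifts.

\item[(H2)] A complex has weights $\leq a$ (or $\geq a$) if its $k$th perverse cohomology has weights $\leq a+k$ (or $\geq a+k$) for all $k$. The functors $f_!,f^*$ preserve the first condition, and $f_*,f^!$ preserve the second. Duality reverses weights.

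\item[(H3)] On a smooth connected variety of dimension $d$, a mixed Hodge module $M$ whose perverse sheaf is a shifted local system is an admissible variation of mixed Hodge structure, and $H^{-d}((W_aM)_x)=W_{a-d}H^{-d}(M_x)$. In a polarisable pure variation, the invariant sections form a constant subvariation which is a direct summand.

\item[(H4)] Let $t$ be a regular function, and let $i,j$ be the inclusions of $\{t=0\}$ and $\{t\neq0\}$. Then $\psi_t[-1]$ is an exact functor from mixed Hodge modules on $\{t\neq0\}$ to those on $\{t=0\}$. The weight filtration of $\psi_tM[-1]$ is the monodromy filtration of $\log T^u$ relative to $L_a=\psi_tW_{a+1}M[-1]$. The natural morphism $i^*j_*M\to\psi_tM$ lifts to complexes of mixed Hodge modules.
\end{enumerate}

The resulting mixed Hodge structure on the cohomology of a quasi-projective variety is Deligne's \cite{saitocomp}. The same follows for cohomology relative to a closed subvariety, which is a direct summand of the cohomology of the double along that subvariety.

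\subsection{Perverse sheaves and homeomorphisms}

The following is a variant of the topological invariance of intersection cohomology \cite{gm}. The coefficient field $\F$ may be any field of characteristic zero.

\begin{lemma}\label{top}\leavevmode
\begin{enumerate}
\item The set $U=U(Z,K)$ is Zariski open and dense in $Z$. Each connected component $U_1$ is an irreducible rational homology manifold, and the fundamental group of its smooth locus surjects onto $\pi_1(U_1)$. If $d=\dim U_1$ and $\mathcal L$ is a local system on $U_1$, then $\mathcal L[d]$ is perverse and its perverse subsheaves are the shifted local subsystems.
\item If $Z$ and $K$ are matched, then $Z\setminus U$ and the irreducible components of $Z$ are matched.
\item The perverse truncations of a matched complex are matched and are the same on both sides. A matched perverse sheaf has the same perverse subsheaves on both sides.
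\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a Whitney stratification of $Z$ adapted to $K$, with connected strata. By local topological triviality $U$ is a union of strata. It is open and contains the open strata, so it is Zariski open and dense. Smooth points are dense, so the dualising complex of $U_1$ is $\F[2d]$. The rank of the top local homology at a point counts the local branches, so $U_1$ is locally irreducible. Hence every connected covering of $U_1$ remains connected over the smooth locus. This gives irreducibility and the statement on $\pi_1$.

Both $\mathcal L[d]$ and its dual $\mathcal L^\vee[d]$ are concentrated in degree $-d$. So $\mathcal L[d]$ is the intermediate extension of its restriction to the smooth locus, and it is simple if $\mathcal L$ is irreducible. In general, a perverse subsheaf of $\mathcal L[d]$ has composition factors of this form, so it is a shifted local system.

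(2) The set $U$ is defined topologically, and the irreducible components of $Z$ are the closures of its connected components.

(3) The conditions defining ${}^pD^{\leq0}$ and ${}^pD^{\geq0}$ involve only Verdier duality and dimensions of supports. So for matched complexes they are the same on both sides. By uniqueness of truncation, it suffices to show that ${}^p\tau_{\leq0}K$, formed on one side, is matched. We use induction on the dimension of the support $Z$ of $K$. Let $j$ and $i$ be the inclusions of $U(Z,K)$ and of its complement in $Z$. By \cite[Theorem 1.4.10]{bbd} there are distinguished triangles
\[
K_1\to K\to j_*\,{}^p\tau_{>0}\,j^*K,\qquad {}^p\tau_{\leq0}K\to K_1\to i_*\,{}^p\tau_{>0}\,i^*K_1.
\]
The first truncation is an ordinary one on each component of $U$, and the second is matched by induction. So all terms are matched. It follows that kernels, images and intermediate extensions of matched perverse sheaves are matched and agree on the two sides.

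Now let $P$ be a simple object of the abelian category of matched perverse sheaves, and define $j$ as above for $K=P$. Choose an irreducible $\mathcal L[d]\subset j^*P$ on one component. The morphism $\pH^0j_!\mathcal L[d]\to P$ is non-zero, hence onto, so $j^*P=\mathcal L[d]$. The morphism $P\to\pH^0j_*\mathcal L[d]$ is non-zero, hence injective. So $P=j_{!*}\mathcal L[d]$, which is simple on each side by (1). Therefore all composition factors of a matched perverse sheaf, taken on either side, are matched. So are all its subobjects, being extensions of such factors.
\end{proof}

\end{document}
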